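# Hyperbolic embedding and Borel extension for KSBA moduli spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli map of a log smooth family of pairs of general type, with values in the KSBA compactification, is uniformly Lipschitz for the Kobayashi pseudodistance of the base. This answers the hyperbolic embedding question of Deng, Lu, Sun and Zuo. It follows that moduli maps extend across normal crossing divisors without any blow-up, which generalizes the de Jong–Oort theorem from curves to all dimensions. We also prove Kobayashi hyperbolicity for moduli of polarized manifolds with semiample canonical bundle. The main tool is a Schwarz lemma for pluricanonical forms whose constant depends only on the dimension.

## 1. Introduction

We work over $\mathbb C$. We write $\Delta(a,r)$ for the disc of centre $a$ and radius $r$, and put $\Delta_r=\Delta(0,r)$ and $\Delta=\Delta_1$. The Kobayashi pseudodistance of $U$ is denoted by $d_U$.

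Fix $n\ge1$, a rational number $v>0$, and finitely many rational numbers $a_i\in(0,1]$. A *log smooth family of type $(n,\mathbf a,v)$* over a complex manifold $U$ is a smooth projective morphism $f:X\to U$ with connected $n$-dimensional fibres, together with a divisor $B=\sum a_iB_i$, such that:

- $\sum B_i$ is a relative simple normal crossing (snc) divisor;
- every fibre $(X_u,B_u)$ has a good minimal model, and $\operatorname{vol}(K_{X_u}+B_u)=v$.

Good minimal models exist automatically if $B=0$, if all $a_i<1$ [BCHM], or if $K_{X_u}+B_u$ is ample. In particular, every smooth projective family of varieties of general type qualifies.

Let $\overline M$ be the projective coarse moduli space of KSBA stable pairs of type $(n,\mathbf a,v)$ [Kol]. Give it the Fubini–Study distance of some projective embedding. The *moduli map* $\phi:U\to\overline M$ sends $u$ to the log canonical model of $(X_u,B_u)$.

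A dense open subset $U$ of a projective variety $Y$ is *hyperbolically embedded* if any two distinct points of $Y$ have neighbourhoods $N,N'$ with $d_U(N\cap U,N'\cap U)>0$. Borel [Bor] proved this property for Baily–Borel compactifications. Deng, Lu, Sun and Zuo asked for the KSBA analogue [DLSZ, Question 1.2]:

> Given a KSBA stable family over a projective variety $Y$, is the open set over which it is smooth hyperbolically embedded in $Y$?

A constant family shows that some hypothesis is implicit. We take it to be finiteness of the moduli map.

**Theorem A.** *There is a constant $C$, depending only on $\overline M$ and its embedding, such that every log smooth family of type $(n,\mathbf a,v)$ over a connected complex manifold $U$ satisfies*
$$d_{\rm FS}(\phi(p),\phi(q))\le C\,d_U(p,q)\qquad(p,q\in U).$$
*If a projective variety $Y$ carries a generically log smooth stable family with finite moduli map, then the open set over which the family is log smooth is hyperbolically embedded in $Y$.*

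**Theorem B.** *Let $Y$ be a complex manifold and $D$ a normal crossing divisor. Consider a log smooth family of type $(n,\mathbf a,v)$ over $U=Y\setminus D$.*

1. *The moduli map extends to a holomorphic map $Y\to\overline M$.*

*If the data are algebraic, then moreover:*

2. *Étale locally on $Y$, with $D=\{t_1\cdots t_l=0\}$, the family of log canonical models extends to a stable family after a Kummer cover $t_i=u_i^e$.*
3. *If it extends to a stable family over the generic points of $D$, then it extends to a stable family over all of $Y$.*

Neither log smoothness nor normal crossings can be dropped. The pairs $(\mathbb P^1,[0]+[\infty]+\frac12[z_1]+\frac12[z_2])$ form a stable family over $(\Delta^*)^2$, which is log smooth away from $z_1=z_2$. Its modulus $z_1/z_2$ does not extend to the origin.

**Theorem C.** *Let $f:X\to V$ be a smooth projective morphism with connected fibres onto a smooth quasi-projective variety. Assume that every fibre has a good minimal model and is birational to at most countably many other fibres. Then $V$ is Kobayashi hyperbolic.*

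*In particular, this holds for a family of polarized manifolds with semiample canonical bundle whose map to Viehweg's moduli space $P_h$ is quasi-finite.*

### Previous results

Viehweg and Zuo [VZ] proved Brody hyperbolicity for moduli of canonically polarized manifolds. To and Yeung [TY] proved Kobayashi hyperbolicity for effectively parametrized families of such manifolds, and Deng [Den] extended this to nef and big canonical bundles. The Calabi–Yau case is also known [BPW].

For general semiample canonical bundles, Deng proved Brody and pseudo-Kobayashi hyperbolicity. The paper [DLSZ] proves the big Picard theorem, *meromorphic* extension across normal crossing divisors, and algebraic hyperbolicity, and offers these as evidence for hyperbolic embeddability. For related results on pairs, see [WW, SZ].

For families of curves, Theorem B is the extension theorem of de Jong and Oort [dJO], preceded by Moret-Bailly's purity theorem [MB]. In higher dimension, properness of the moduli stack gives an extension only after an alteration of the base.

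To my knowledge, Theorems A and B are new for $n\ge2$, even for canonically polarized manifolds. Theorem C upgrades Deng's results for semiample canonical bundles to Kobayashi hyperbolicity, in every Kodaira dimension and without injectivity of the Kodaira–Spencer map.

### Method

Popa and Schnell [PS], studying Kodaira dimension, apply the Viehweg–Zuo construction to a line bundle in $f_*\omega_{X/Y}^m$ *with no positivity assumption*. Using fibre powers, they also apply it to $\det f_*\omega^m_{X/Y}$.

We apply this idea to an arbitrary pluricanonical form over a disc and obtain a Schwarz lemma (§2). The determinant construction then turns projective coordinates on $\overline M$ into pluricanonical forms of comparable size (§3).

The combination of iterated Kodaira–Spencer classes into one negatively curved metric follows [Sch, TY, BPW, Den]. The norm we use is that of Narasimhan and Simha.

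## 2. A Schwarz lemma for pluricanonical forms

For a meromorphic $m$-canonical form $\alpha$ on a projective variety, put
$$\nu(\alpha)=\Big(\int|\alpha|^{2/m}\Big)^{1/2}.$$
This is a birational invariant. It is subadditive, and $\nu(c\alpha)=|c|^{1/m}\nu(\alpha)$.

In this section, $f:X\to\Delta$ is smooth and projective with connected $n$-dimensional fibres, $R$ is a reduced relative snc divisor, and
$$s\in H^0\big(X,\omega_{X/\Delta}^m((m-1)R)\big).$$
The bound $m-1$ on the pole order is equivalent to finiteness of all $\nu(s_t)$. By dominated convergence, $\nu(s_t)$ is continuous in $t$. We write $\partial\bar\partial$ for $\partial^2/\partial t\,\partial\bar t$.

**Proposition 2.1.** *If $\nu(s_t)\le1$ on $\Delta$, then $\nu(s_t)^2-n(n+1)\log(1-|t|^2)$ is subharmonic.*

*Proof.* We may assume $s\not\equiv0$. By rescaling and passing to a limit, we may assume that the data are defined near $\overline\Delta$.

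*Step 1: the cyclic cover.* Put $K=\omega_{X/\Delta}(R)$, so that $s$ is a section of $K^m$ vanishing on $R$. Let $\pi:Z\to X$ be a projective resolution of the cyclic cover $\{\tau^m=s\}\subset K$ such that $G=\pi^{-1}(R)_{\rm red}$ is snc. The manifold $Z$ may be disconnected. Fix a Kähler form on it.

Choose a finite set $T\subset\overline\Delta$ outside which $Z\to\Delta$ is smooth and each component of $Z_t$ dominates $X_t$. Over $\Delta\setminus T$, the primitive cohomology $H^n_{\rm prim}(Z_t)$ is a polarized variation of Hodge structure. Let $\theta$ be its Higgs field evaluated on $\partial/\partial t$.

The tautological section $\tau$ of $\pi^*K$ vanishes on $G$. Hence $\alpha\mapsto\tau\,\pi^*\alpha$ defines maps
$$\pi^*\big(\Omega_X^p(\log R)\otimes K^{-1}\big)\longrightarrow\Omega_Z^p(\log G)(-G)\subset\Omega_Z^p. \tag{2.1}$$
They commute with $dt\wedge$. For $t\notin T$, they therefore map the pullback of the sequence
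$$0\to\Omega_{X_t}^{p-1}(\log R_t)\otimes K^{-1}\to\Omega_X^p(\log R)|_{X_t}\otimes K^{-1}\to\Omega^p_{X_t}(\log R_t)\otimes K^{-1}\to0 \tag{2.2}$$
to the sequence $0\to\Omega_{Z_t}^{p-1}\to\Omega_Z^p|_{Z_t}\to\Omega^p_{Z_t}\to0$. The connecting map of the latter is $\pm\theta$.

The section $1$ of $\Omega^n_{X/\Delta}(\log R)\otimes K^{-1}=\mathcal O_X$ maps to a holomorphic section $\sigma_0$ of $H^{n,0}$. Put
$$\sigma_j=\theta^j\sigma_0,\qquad h_j=\|\sigma_j\|^2.$$
After multiplying the Hodge metric by a constant, we have $h_0=\nu(s_t)^2\le1$. Also $h_{n+1}=0$.

*Step 2: each $h_j$ is bounded on $\overline\Delta\setminus T$.* This is where smoothness of $f$ is used. Choose a $C^\infty$ section $\xi$ of $T_X(-\log R)$ lifting $\partial/\partial t$. In Dolbeault cohomology, the connecting map of (2.2) is, up to sign, contraction with $\bar\partial\xi|_{X_t}$.

Thus the $j$-th iterated image of $1$ is represented, for all $t$ at once, by a smooth $(0,j)$-form on $X$ with values in $\Omega_{X/\Delta}^{n-j}(\log R)\otimes K^{-1}$. Lift it smoothly to $\Omega_X^{n-j}(\log R)\otimes K^{-1}$ and apply (2.1). We obtain a smooth form $\beta_j$ on *all* of $Z$ whose restriction to $Z_t$ represents $\pm\sigma_j(t)$.

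The Hodge norm of a primitive class is a fixed multiple of the $L^2$ norm of its harmonic representative. Therefore
$$h_j(t)\le C\sup|\beta_j|^2\operatorname{vol}(Z_t).$$
The volume is independent of $t$, so $h_j$ is bounded.

*Step 3: the curvature estimate.* Griffiths' curvature formula reads
$$\partial\bar\partial h_j=\|\nabla'\sigma_j\|^2+\|\theta^*\sigma_j\|^2-h_{j+1}, \tag{2.3}$$
where $\nabla'$ is the Chern derivative along $\partial/\partial t$. For $j\ge1$ we have $h_j=\langle\sigma_{j-1},\theta^*\sigma_j\rangle$. Hence, where $h_j>0$, the Cauchy–Schwarz inequality gives
$$\partial\bar\partial\log h_j\ge\frac{h_j}{h_{j-1}}-\frac{h_{j+1}}{h_j}. \tag{2.4}$$

Set $b_j=n(n+1)-j(j-1)$, so that $b_j-b_{j+1}=2j$ and $b_{n+1}=0$. Put $c_0=1$, $c_j=b_1\cdots b_j$, and
$$\rho=\max_{1\le j\le n}(h_j/c_j)^{1/j}.$$
Then $h_i\le c_i\rho^i$ for $0\le i\le n+1$. At a point where $h_j=c_j\rho^j>0$ with $j\ge1$, inequality (2.4) yields
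$$\tfrac1j\,\partial\bar\partial\log h_j\ge\tfrac1j(b_j-b_{j+1})\rho=2\rho. \tag{2.5}$$

For $\varepsilon>0$, consider
$$\Phi=(1-|t|^2)^2\rho\prod_{a\in T}\Big|\frac{t-a}2\Big|^\varepsilon.$$
By Step 2, it extends continuously to $\overline\Delta$ and vanishes on $T\cup\partial\Delta$. Suppose that it has a positive maximum at $t_0$, and let $j$ realize $\rho(t_0)$. Replacing $\rho$ by $(h_j/c_j)^{1/j}$ gives a smooth function that still has a maximum at $t_0$. Applying $\partial\bar\partial\log$ and (2.5), we get $\rho(t_0)\le(1-|t_0|^2)^{-2}$. Hence $\Phi\le1$.

Letting $\varepsilon\to0$ gives $\rho\le(1-|t|^2)^{-2}$. By (2.3),
$$\partial\bar\partial h_0\ge-h_1\ge-\frac{n(n+1)}{(1-|t|^2)^2}.$$
This proves subharmonicity outside $T$. It holds across $T$ by continuity. ∎

**Theorem 2.2.** *There is a constant $C_n$, depending only on $n$, with the following properties.*

(a) *For every disc $\Delta(a,r)\subset\Delta$, we have $\nu(s_a)\le C_n\operatorname{avg}_{\Delta(a,r)}\nu(s_t)$.*

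(b) *If $s_0=0$, then $\nu(s_t)\le C_n|t|^{1/m}\sup_{z\in\Delta}\nu(s_z)$.*

*Proof.* (a) Write $\nu(t)=\nu(s_t)$. It suffices to treat the unit disc, with $s\not\equiv0$ and the data defined near $\overline\Delta$. We use a standard point-selection argument.

Let $a$ maximize $(1-|t|)^2\nu(t)$, and put $r=(1-|a|)/2$. Then $\nu\le4\nu(a)$ on $\Delta(a,r)$. Define $\eta\in(0,1)$ by
$$-16n(n+1)\log(1-\eta^2)=\tfrac12.$$
Apply Proposition 2.1 on $\Delta(a,r)$ and average over $\Delta(a,\eta r)$. This gives
$$\nu(a)^2\le4\nu(a)\operatorname{avg}_{\Delta(a,\eta r)}\nu+\tfrac12\nu(a)^2.$$
Therefore $\nu(0)\le4r^2\nu(a)\le32\eta^{-2}\operatorname{avg}_\Delta\nu$.

(b) Normalize the supremum to be $1$ and write $s=ts'$. Then $\nu(s'_t)\le|t|^{-1/m}\le|t|^{-1}$. Thus $\nu(s'_a)\le2$ for $|a|\ge\frac12$. For $|a|\le\frac12$, the average of $|t|^{-1}$ over $\Delta(a,\frac12)$ is at most $8$, so (a) bounds $\nu(s'_a)$. Enlarging $C_n$ proves (b). ∎

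## 3. Bounded forms over the KSBA moduli space

We use the following known facts.

**(K1)** Stable pairs of type $(n,\mathbf a,v)$ form a proper Deligne–Mumford stack with projective coarse space. Let $g:(\mathcal X,\mathcal B)\to\mathcal M$ be the universal family over a reduced irreducible component. For sufficiently large and divisible $m$, the sheaf $L=\omega^{[m]}_{\mathcal X/\mathcal M}(m\mathcal B)$ is invertible, relatively very ample, compatible with base change, and has no higher cohomology on fibres. A power of $\lambda=\det g_*L$ descends to an ample line bundle on the coarse space. See [Kol, Ch. 8] and [Fu2, KP, PX].

**(K2)** Over a smooth base, a family $g:(\mathcal X,\mathcal B)\to S$ is locally stable if and only if $(\mathcal X,\mathcal B+g^*D)$ is semi-log canonical for every local snc divisor $D$ on $S$ [Kol, Thm. 4.54]. When the general fibre is normal, these pairs are log canonical.

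**(K3)** Suppose that one fibre of an algebraic log smooth family over a smooth variety has a good minimal model. Then all fibres do, log plurigenera are constant, and the relative ample model exists and restricts to the ample model of each fibre [HMX, Thm. 1.2, Cor. 1.4]. In the general type case, this relative model is a stable family by (K2).

Fix one of the finitely many components $\mathcal M$ whose general member is normal. Let $M\subset\overline M$ be its coarse space. Let $\Sigma\subset\mathcal X$ be the union of $\operatorname{Supp}\mathcal B$ and the non-smooth locus of $g$. Its complement is dense in every fibre.

Choose continuous Hermitian metrics on $L$ and $\lambda$, for example by descending powers to the coarse spaces. For a local generator $e$ of $L$, the expression
$$\mu_y=|e|^{2/m}/\|e\|^{2/m}$$
defines a measure on $\mathcal X_y\setminus\Sigma$. Its total mass may be infinite.

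**Lemma 3.1.** *Let $u$ be a section of a Hermitian line bundle on $\mathcal X$ that vanishes on $\Sigma$. For every $\varepsilon>0$,*
$$\sup_{y\in M}\int_{\mathcal X_y\setminus\Sigma}\|u\|^\varepsilon\,d\mu_y<\infty.$$

*Proof.* We may assume $u\not\equiv0$. Replace $\mathcal M$ by a projective variety $S$ that is finite and surjective over it, and put $d=\dim S$. Since $g$ is a submersion outside $\Sigma$, the integral is lower semicontinuous in $y$. It therefore suffices to bound it on a dense Zariski open subset of $S$.

By weak toroidalization [ADK, Thm. 1.1], there are projective birational morphisms $W\to\mathcal X$ and $S'\to S$, and a compatible toroidal morphism of smooth snc pairs
$$g':(W,E)\to(S',D).$$
Moreover, $W\setminus E\to\mathcal X$ is an open embedding and $u$ has no zeros on $W\setminus E$. Let $\pi:W\to\mathcal X'=\mathcal X\times_SS'$ be the induced map. By compactness, it suffices to bound the fibre integrals on a neighbourhood of each point $p\in W$.

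Choose algebraic functions $t_1,\dots,t_d$ near $g'(p)$ that are local coordinates up to additive constants, with $D=\{t_1\cdots t_d=0\}$. Choose $z_1,\dots,z_{n+d}$ near $p$ in the same way for $E$. Let $z_1,\dots,z_l$ be those vanishing at $p$. Since $g'$ is toroidal, the forms $d\log t_j$ are linearly independent in $\Omega_W^1(\log E)|_p$.

Let $e$ generate $L$ near $\pi(p)$. Up to units,
$$\pi^*\Big(e\otimes\big(\textstyle\bigwedge_j d\log t_j\big)^m\Big)=\prod_{i\le l}z_i^{c_i}\,\big(\textstyle\bigwedge_i d\log z_i\big)^m,\qquad \pi^*u=\prod_{i\le l}z_i^{d_i}.$$
Here $d_i\ge0$, and $c_i\ge0$ by (K2). Put
$$J=\{i\le l:c_i=d_i=0\}.$$

*We claim that the matrix $(\operatorname{ord}_{z_i}t_j)_{i\in J,\,j\le d}$ has rank $|J|$.* Choose $p'$ near $p$ at which exactly the $z_i$ with $i\in J$ vanish. Then $u(\pi(p'))\ne0$, so near $\pi(p')$ the family is smooth and has no boundary. Let $x_1,\dots,x_n$ be fibre coordinates there.

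Since $c_i=0$ for $i\in J$, the forms $\pi^*dx_1,\dots,\pi^*dx_n,d\log t_1,\dots,d\log t_d$ are a basis of $\Omega^1_W(\log E)|_{p'}$. The residue map from this space onto $\mathbb C^J$ kills the $\pi^*dx_i$. So the residues of the $d\log t_j$ span $\mathbb C^J$, which proves the claim.

By the claim, the $d\log t_j$ and the $d\log z_i$ with $i\notin J$ span $\Omega^1_W(\log E)|_p$. Hence there is an $n$-element set $I$, disjoint from $J$, such that the $d\log t_j$ and the $d\log z_i$ with $i\in I$ form a basis. On the fibres near $p$, we obtain
$$\|u\|^\varepsilon d\mu_y\le C\prod_{i\in I}|z_i|^{\eta-2}\,\Big|\bigwedge_{i\in I}dz_i\Big|^2,\qquad\eta=\min(\varepsilon,2/m).$$

The rational map $(g',z_I):W\dashrightarrow S'\times\mathbb C^n$ is locally biholomorphic near $p$ outside $E$. Its fibres in that region therefore have at most as many points as its generic degree. Since $\prod|z_i|^{\eta-2}$ is integrable on bounded subsets of $\mathbb C^n$, the fibre integrals are uniformly bounded. ∎

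Choose $a>0$ such that $\lambda^a$ descends to a very ample line bundle $A$ on $M$. From now on, give $A$ a Fubini–Study metric. Let $r=\operatorname{rk}g_*L$, and let $\mathcal X^r$ be the $r$-fold fibre power over $\mathcal M$.

**Proposition 3.2.** *There are a multiple $k$ of $m$ and finitely many sections*
$$w_I\in H^0\big(\mathcal X^r,(L^{k/m})^{\boxtimes r}\otimes A^{-1}\big)$$
*such that the function*
$$\Psi(y)=\sum_I\nu(\xi\,w_{I,y}),\qquad \xi\in A_y,\quad\|\xi\|=1,$$
*is bounded above and below on $M$ by positive constants. Here $\xi w_{I,y}$ is regarded as a meromorphic $k$-canonical form on $\mathcal X_y^r$.*

*Proof.* For large $b$, a power of $L\otimes g^*\lambda^b$ descends to an ample line bundle on the coarse space of $\mathcal X$. Hence, for some $c>0$, there are finitely many sections $u_i$ of $(L\otimes g^*\lambda^b)^c$ whose common zero set is exactly $\Sigma$.

For a local frame $e_1,\dots,e_r$ of $g_*L$, put
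$$\delta=\det\big(e_i(x_j)\big)\otimes(e_1\wedge\dots\wedge e_r)^{-1}.$$
This is independent of the frame, so it is a global section of $L^{\boxtimes r}\otimes\lambda^{-1}$. For $I=(i_1,\dots,i_r)$, define
$$w_I=\delta^{\,a+rbc}\,u_{i_1}(x_1)\cdots u_{i_r}(x_r),\qquad k=m(a+rbc+c).$$
These are sections of the stated bundle.

The function $\|\delta\|$ is bounded, so
$$\nu(\xi w_{I,y})^2\le C\prod_{j=1}^r\int\|u_{i_j}\|^{2/k}d\mu_y.$$
Lemma 3.1 gives the upper bound.

The fibre $\mathcal X_y$ is reduced, and $\mathcal X_y\setminus\Sigma$ is dense in it. So there are $r$ points outside $\Sigma$ that impose independent conditions on $H^0(\mathcal X_y,L)$. At this $r$-tuple $\delta\ne0$, and hence some $w_I\ne0$. Thus $\Psi>0$ everywhere. Its pullback to the projective variety $S$ is lower semicontinuous, so it has a positive minimum. ∎

## 4. Proofs of Theorems A and B

*Proof of Theorem A.* First consider a family defined near $\overline\Delta$. It is induced by a holomorphic map to the open subset of a product of Hilbert schemes that parametrizes log smooth configurations $(X_t,B_{1,t},B_{2,t},\dots)$. Let $H$ be a resolution of the Zariski closure of the image in this open subset. The disc lifts to $H$.

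By (K3), the relative log canonical model over $H$ is a stable family with normal fibres. It maps $H$ to one of the components $\mathcal M$ of §3. In particular, $\phi:\Delta\to M$ is holomorphic.

Let $x\in H^0(M,A)$ be a linear form of norm one vanishing at $\phi(0)$. A pair and its log canonical model have the same log pluricanonical forms. By the Künneth formula, each $xw_I$ therefore gives a relative $k$-canonical form $s_I$ on the smooth family $X^r\to\Delta$. Its poles lie on the relative snc divisor $\sum_j\operatorname{pr}_j^{-1}(\operatorname{Supp}B)$. By birational invariance of $\nu$,
$$\sum_I\nu(s_{I,t})=\|x(\phi(t))\|^{1/k}\,\Psi(\phi(t)).$$

The upper bound on $\Psi$ shows that the $\nu(s_{I,t})$ are uniformly bounded. In particular, the poles have order at most $k-1$. Also $s_{I,0}=0$. Theorem 2.2(b) and the lower bound on $\Psi$ now give
$$\|x(\phi(t))\|\le C|t|,$$
with $C$ depending only on the choices made for $\mathcal M$.

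The supremum of the left side over all such $x$ is $\sin d_{\rm FS}(\phi(0),\phi(t))$. Hence $\|\phi'(0)\|\le C$. There are finitely many components, and different embeddings give comparable norms on tangent vectors. Rescaling and applying automorphisms of the disc, we conclude that every family over $\Delta$ satisfies
$$\|\phi'(t)\|_{\rm FS}\le\frac{C}{1-|t|^2}. \tag{4.1}$$
The distance inequality follows from the definition of $d_U$ by chains of discs. It also shows that $\phi$ is continuous on $U$. Being holomorphic on discs, $\phi$ is holomorphic.

Finally, suppose that $\bar\phi:Y\to\overline M$ is finite, and let $U\subset Y$ be the log smooth locus. Estimate (4.1) applies to all discs in $U$, even if $U$ is singular. Given $p\ne q$ in $Y$, choose a neighbourhood $N$ of $p$ such that $q\notin\overline N$ and $\partial N$ misses $\bar\phi^{-1}(\bar\phi(p))$. Then $\bar\phi(\partial N)$ has distance $2\varepsilon>0$ from $\bar\phi(p)$.

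A chain of discs in $U$ from a point near $p$ to a point near $q$ traces a path that crosses $\partial N$. By (4.1), its length is at least $\varepsilon/C$. Thus $U$ is hyperbolically embedded in $Y$. ∎

*Proof of Theorem B.* (1) The statement is local. After enlarging $D$, we may assume $U=(\Delta^*)^d\subset Y=\Delta^d$. Fix all coordinates but one, obtaining a map $\psi:\Delta^*\to\overline M\subset\mathbb P^N$. By (4.1), applied on the universal cover,
$$\int_{0<|t|<r}\psi^*\omega_{\rm FS}\le\frac C{|\log r|},$$
uniformly in the fixed coordinates.

We use two standard facts [MS, Thm. 4.1.2, Lemma 4.3.1]. A holomorphic map of finite area from a punctured disc to $\mathbb P^N$ extends across the puncture. Also, there is $\hbar>0$ such that a holomorphic map $\Delta(a,r)\to\mathbb P^N$ of area less than $\hbar$ has derivative at most $C/r$ at $a$.

Choose $r$ so small that the area bound above is less than $\hbar$. Then all first partial derivatives of $\phi$ are uniformly bounded on $(\Delta_{r/2}^*)^d$. So $\phi$ is Lipschitz there for the Euclidean metric and extends continuously. The extension is holomorphic by Riemann's theorem.

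(2), (3) For algebraic data, the extension in (1) is rational and holomorphic, hence a morphism. Étale locally over $\overline M$, the moduli stack is $[Q/G]$ with $Q$ affine and $G$ finite [AV, Lemma 2.2.3]. By (1), we may localize $Y$ so that it maps to $Q/G$.

The stable family on $U$ then corresponds to a $G$-torsor $P\to U$ and an equivariant map $P\to Q$. If $P$ extends to a torsor $\overline P\to Y$, this map extends too, because $Q\to Q/G$ is finite and $\overline P$ is normal.

By Abhyankar's lemma, the torsor extends after a Kummer cover. This proves (2). In case (3), the torsor is unramified in codimension one, so it extends by Zariski–Nagata purity. The local extensions glue: the Isom schemes are finite and $Y$ is normal, so isomorphisms over $U$ extend uniquely. ∎

## 5. Proof of Theorem C

Now $B=0$. For a smooth projective family, put $E_m=f_*\omega^m_{X/V}$. By invariance of plurigenera [Siu, Pa], this sheaf is locally free and commutes with base change. We consider only those $m$ for which its rank $r$ is positive.

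### 5.1. Uniform frames

**Proposition 5.1.** *There are constants $r_0,C>0$, depending only on $n,m,r$, with the following property. For every smooth projective family over $\Delta$, the bundle $E_m$ has a frame $s_1,\dots,s_r$ on $\Delta_{r_0}$ such that*
$$C^{-1}\max|c_i|^{1/m}\le\nu\Big(\sum c_is_{i,t}\Big)\le C\max|c_i|^{1/m}\qquad(t\in\Delta_{r_0},\ c\in\mathbb C^r).$$

*Proof.* We first prove the following statement, with $C_1$ depending only on $n$.

$(*)$ *If $|a|\le\frac18$, every $\alpha\in E_m|_a$ extends to a section $s$ with $\nu(s_t)\le C_1\nu(\alpha)$ on $\Delta_{1/2}$.*

We use the $L^{2/m}$ extension argument of Berndtsson and Păun [BP]. Assume $\alpha\ne0$. Take any extension $s$ over $\Delta$, and put $I(s)=\int_{\Delta(a,3/4)}\nu(s_t)^2$.

The singular metric $|s|^{-2(m-1)/m}$ on $\omega_{X/\Delta}^{m-1}$ is semipositive. The Ohsawa–Takegoshi theorem for projective families [Siu, Pa] gives another extension $s'$ over $\Delta(a,\frac34)$ with
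$$\int_{\Delta(a,3/4)}\int_{X_t}\frac{|s'|^2}{|s|^{2(m-1)/m}}\le C_0\,\nu(\alpha)^2,$$
where $C_0$ is universal. Hölder's inequality gives
$$I(s')\le\big(C_0\nu(\alpha)^2\big)^{1/m}I(s)^{1-1/m}.$$
After finitely many iterations, $I(s)\le2C_0\nu(\alpha)^2$. Theorem 2.2(a), applied on discs of radius $\frac18$, now proves $(*)$.

Choose a basis $\alpha_1,\dots,\alpha_r$ of $E_m|_0$ that maximizes the absolute value of the determinant subject to $\nu(\alpha_i)\le1$. By Cramer's rule,
$$\nu\Big(\sum c_i\alpha_i\Big)\ge\max|c_i|^{1/m}.$$
Extend each $\alpha_i$ to $s_i$ by $(*)$. Let $s=\sum c_is_i$ with $\max|c_i|=1$. Then $\nu(s_t)\le rC_1$ on $\Delta_{1/2}$, which is the upper bound.

For $|a|\le\frac18$, let $s'$ be an extension of $s_a$ given by $(*)$. The section $s-s'$ vanishes at $a$ and is uniformly bounded on $\Delta_{1/2}$. Theorem 2.2(b), applied on $\Delta(a,\frac14)$, gives
$$1\le\nu(s_0)\le\nu(s'_0)+\nu(s_0-s_0')\le C_1\nu(s_a)+C_2|a|^{1/m}.$$
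The lower bound follows once $r_0\le\frac18$ and $C_2r_0^{1/m}\le\frac12$. ∎

Define a continuous metric on $\det E_m$ by requiring
$$\max\{\|\alpha_1\wedge\dots\wedge\alpha_r\|:\nu(\alpha_i)\le1\}=1.$$
This metric commutes with base change and depends only on the birational class of the fibre. Proposition 5.1 gives the following property, with constants independent of $\gamma$.

**(H)** *For every holomorphic map $\gamma:\Delta\to V$, the bundle $\gamma^*\det E_m$ has a generator on $\Delta_{r_0}$ whose norm lies in $[C^{-1},C]$.*

### 5.2. Growth at the boundary

**Lemma 5.2.** *Let $w$ be continuous on $\Delta^*$, with $w=o(|\log|t||)$ at $0$. Suppose that for every holomorphic map $\gamma:\Delta\to\Delta^*$, the function $w\circ\gamma$ differs by at most $C_0$ from a harmonic function on $\Delta_{r_0}$. Then*
$$|w(t)|\le\max_{|z|=1/e}|w(z)|+C\big(1+\log|\log|t||\big)\qquad(0<|t|\le1/e),$$
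*where $C$ depends only on $r_0$ and $C_0$.*

*Proof.* On the universal cover, convolve $w$ with a smooth nonnegative kernel of mass one that depends only on hyperbolic distance and has sufficiently small support. The result $\tilde w$ descends to $\Delta^*$.

This convolution reproduces harmonic functions. Hence $|\tilde w-w|\le2C_0$, and the hyperbolic Laplacian of $\tilde w$ is bounded in terms of $r_0$ and $C_0$.

The function $\log|\log|t||$ has constant negative hyperbolic Laplacian. So both functions $\pm\tilde w-C\log|\log|t||$ are subharmonic for a suitable $C$. Add $\varepsilon\log|t|$, apply the maximum principle on $0<|t|\le1/e$, and let $\varepsilon\to0$. ∎

Let $Y$ be a smooth projective compactification of $V$ with snc boundary $D$. Let $Z\subset Y$ be a positive-dimensional subvariety meeting $V$. By hypothesis, the family over $Z\cap V$ has maximal variation. We use three known results.

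- There is an alteration $\psi:Z'\to Z$, with $Z'$ smooth and projective, over which the family has a weakly semistable birational model $f':X'\to Z'$ [AK]. This model is toroidal and flat, has reduced fibres, and has canonical Gorenstein total space.
- Since the fibres have good minimal models, every $E'_m=f'_*\omega^m_{X'/Z'}$ is locally free and nef [Fu1, Thm. 1.6 and its proof].
- By maximal variation, $\det E'_m$ is big for some $m$ [Kaw, Thm. 1.1].

Near a general point of any prime divisor $\{u=0\}\subset Z'$, a local generator $e'$ of $\det E'_m$ satisfies
$$C^{-1}\le\|e'\|\le C|\log|u||^C. \tag{5.1}$$
For the upper bound, sections of $E'_m$ are logarithmic pluricanonical forms. Integration in monomial coordinates bounds their $\nu^2$ by $C|\log|u||^n$. For the lower bound, at a general point $z$ of the divisor, $E'_m|_z$ injects into the pluricanonical sections of the reduced fibre $X'_z$. So $\nu$ is positive on its unit sphere, and lower semicontinuity gives a uniform lower bound nearby.

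Apply this with $Z=Y$. Let $\sigma$ be a nonzero rational section of $\det E_m$. By (5.1), near a general point of a component $D_i=\{t_i=0\}$ of $D$, we have
$$\log\|\sigma\|=q_i\log|t_i|+O\big(\log|\log|t_i||\big)$$
for some $q_i\in\mathbb Q$. Define
$$\Lambda_m=\overline{\operatorname{div}_V\sigma}+\sum q_iD_i.$$
If $a\Lambda_m$ is integral, then $\mathcal O_Y(a\Lambda_m)$ extends $(\det E_m)^a$.

**Proposition 5.3.** *Near every point of $Y$, with $D=\{t_1\cdots t_l=0\}$, a local generator $\zeta$ of $\mathcal O_Y(a\Lambda_m)$ satisfies*
$$\big|\log\|\zeta\|\big|\le C\Big(1+\sum_{i\le l}\log|\log|t_i||\Big). \tag{5.2}$$
*Moreover, $\psi^*\Lambda_m\sim_{\mathbb Q}\det E'_m$ for every $Z$ and $\psi$ as above.*

*Proof.* Put $w=\log\|\zeta\|$, and fix all coordinates except one $t_i$ with $i\le l$. For general values of the fixed coordinates, $w=o(|\log|t_i||)$ by the definition of $\Lambda_m$. By (H), Lemma 5.2 applies with uniform constants. By continuity, its conclusion holds for all values of the fixed coordinates outside the other boundary components.

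Apply this successively to $t_1,\dots,t_l$. Since $w$ is bounded where $|t_1|=\dots=|t_l|=1/e$ and the remaining coordinates are small, we obtain (5.2).

The bundles $\psi^*\mathcal O_Y(a\Lambda_m)$ and $(\det E'_m)^a$ are isometrically identified over a dense Zariski open subset of $Z'$. By (5.1) and (5.2), this identification has neither a zero nor a pole along any prime divisor. It is therefore an isomorphism. ∎

### 5.3. Conclusion

By Proposition 5.3, every $\Lambda_m$ is nef. Moreover, for each positive-dimensional $Z$ meeting $V$, some $\Lambda_m|_Z$ is big.

Nakamaye's theorem [Laz, §10.3] says that the augmented base locus $\mathbf B_+(\Lambda)$ of a nef and big divisor is the union of the positive-dimensional subvarieties $Z$ with $\Lambda^{\dim Z}\cdot Z=0$. Each of its irreducible components is such a subvariety.

Among the big finite sums of the divisors $\Lambda_m$, choose $\Lambda$ with $\mathbf B_+(\Lambda)$ minimal. Suppose that a component $Z$ of $\mathbf B_+(\Lambda)$ meets $V$, and choose $m$ with $\Lambda_m|_Z$ big. Adding a nef divisor cannot enlarge $\mathbf B_+$. By minimality, $Z$ is also a component of $\mathbf B_+(\Lambda+\Lambda_m)$. This contradicts $(\Lambda+\Lambda_m)^{\dim Z}\cdot Z>0$. Hence $\mathbf B_+(\Lambda)\subset D$.

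For a sufficiently large and divisible $a$, there are therefore sections $x_0,\dots,x_N$ of $\mathcal O_Y(a\Lambda-D)$ that define an embedding $\iota:V\to\mathbb P^N$. Regarded as sections of $\mathcal O_Y(a\Lambda)$, they have bounded norm on $V$ by (5.2).

Let $\gamma:\Delta\to V$ be holomorphic. By (H), on a disc of fixed radius the bundle $\gamma^*\mathcal O_Y(a\Lambda)$ has a generator whose norm is uniformly bounded above and below. In this frame, the $\gamma^*x_j$ are uniformly bounded holomorphic functions. Cauchy's estimate gives
$$\max_j\|x_j(\gamma(0))\|\cdot\|(\iota\circ\gamma)'(0)\|_{\rm FS}\le C,$$
with $C$ independent of $\gamma$. The left side is the length of $\gamma'(0)$ in a continuous positive definite Hermitian metric on $V$. Thus $d_V$ dominates a positive multiple of the associated distance, and $V$ is Kobayashi hyperbolic.

It remains to check the hypotheses for a polarized family with semiample canonical bundle and quasi-finite map to $P_h$. Here polarizations are taken up to numerical equivalence. Each fibre is its own good minimal model.

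Fix a fibre $X_0$. For each fibre birational to it, choose a birational map to $X_0$. Such a map is an isomorphism in codimension one, so it transports the polarization to a class in the countable group $\operatorname{NS}(X_0)$. If two fibres give the same class, the birational map between them matches ample classes. It is then an isomorphism of numerically polarized manifolds. By quasi-finiteness, only countably many fibres are birational to $X_0$. This completes the proof of Theorem C. ∎
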